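# The Galois cohomology of all completed link groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the mod $p$ cohomology of the pro-$p$ completion of the group of any link in $S^3$. The completion is a free pro-$p$ product of the completed groups of canonical sublinks, and its cohomological dimension is at most 2. A nonsplit link group has the same cohomology as its completion exactly when the completion is freely indecomposable. These results follow from a prime decomposition theorem for pro-$p$ completions of closed orientable 3-manifold groups.

## 1. Introduction

Fix a prime $p$ and put $k=\mathbb F_p$. A group $\Gamma$ with pro-$p$ completion $G$ is *$p$-good* if inflation $H^*(G,k)\to H^*(\Gamma,k)$ is an isomorphism. It is *cohomologically complete* if it is $p$-good for every $p$. For a tame link $L\subset S^3$, write $\Gamma_L=\pi_1(S^3\setminus L)$, and let $G_L$ be its pro-$p$ completion.

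### Previous results

Blomer, Linnell and Schick [BLS], building on Labute [La], proved that $\Gamma_L$ is cohomologically complete if $L$ is *primitive*. This means that for every prime $q$, the graph joining components whose linking number is nonzero modulo $q$ is connected. It is the best general result on links that I know of.

Hillman, Matei and Morishita [HMM, §1.2] had asserted that all link groups are $p$-good, and had deduced $\operatorname{cd}G_L\le2$. Bridson and Reid [BR] disproved the first assertion using homology boundary links. This left the dimension bound without proof, and left open which links are $p$-good.

For orientable $PD_3$-groups, Kochloukova and Zalesskii [KZ] divided the possible pro-$p$ completions into four cases; see also [We]. As sharpened by Hillman and Kochloukova [HK, Theorem A], the completion

- is finite cyclic or generalized quaternion, or
- is a pro-$p$ $PD_3$-group, or
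- is $\mathbb Z_p$ or the infinite dihedral pro-2 group, or
- has open subgroups of unbounded deficiency.

No structure theorem is given in the last case. Whether the completion can have finite cohomological dimension greater than 3 is recorded as open in [HK, §4].

### New results

Write $\amalg$ for the free pro-$p$ product. A nontrivial pro-$p$ group is *indecomposable* if it is not the free product of two nontrivial subgroups. Call a link $L$ *$p$-connected* if $G_L$ is indecomposable.

**Theorem A.** *Let $L$ be any link with $d$ components, and suppose that it is the split union of $r$ nonsplit links.*

1. *The maximal $p$-connected sublinks $L_1,\dots,L_s$ partition $L$, and*
$$G_L\cong G_{L_1}\amalg\dots\amalg G_{L_s}.$$
2. *We have $\operatorname{cd}G_L\le 2$, and*
$$H^n(G_L,k)\cong\bigoplus_{i=1}^s H^n(S^3\setminus L_i;k)\qquad(n\ge1).$$
*In particular $\dim H^2(G_L,k)=d-s$.*
3. *Inflation $H^n(G_L,k)\to H^n(\Gamma_L,k)$ is bijective for $n\ne2$. For $n=2$ it is injective, with cokernel of dimension $s-r$.*

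*Thus a nonsplit link has a $p$-good group if and only if $G_L$ is indecomposable.*

Classical invariants often decide the criterion. Call a link *detected* if its multivariable Alexander polynomial is nonzero, or if one of its shortest nonzero Milnor invariants involves all its components. Both conditions are over $\mathbb Z$, not modulo $p$.

**Corollary B.**

1. *Join two components of $L$ if they lie in a common detected sublink. If the resulting graph is connected, then $\Gamma_L$ is cohomologically complete. In particular this holds if the graph of nonzero linking numbers is connected.*
2. *The group of every alternating link is cohomologically complete.*
3. *Let $L$ be a nonsplit link with at least two components, all of whose proper sublinks have vanishing Milnor invariants. (This covers nonsplit two-component links and Brunnian links.) Then $\Gamma_L$ is $p$-good if and only if some Milnor invariant of $L$ is nonzero.*
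4. *For every $\ell\ge2$ there is a nonsplit three-component link whose group is $p$-good exactly when $p$ divides $\ell$.*

The theorem of [BLS] is a special case of the last sentence of (1). The main step towards Theorem A is the following.

**Theorem C.** *Let $\Gamma$ be the fundamental group of a closed orientable 3-manifold, or an orientable $PD_3$-group. Its pro-$p$ completion is a finite free pro-$p$ product of finite cyclic groups, generalized quaternion groups, copies of $\mathbb Z_p$, and pro-$p$ $PD_3$-groups.*

The completion therefore has cohomological dimension $0$, $1$, $3$ or $\infty$. This answers the question in [HK].

Call a pro-$p$ group $G$ *one-ended* if it is infinite and $H^1(G,k[[G]])=0$. We need the following analogue of Stallings' theorem.

**Theorem D.** *A finitely generated, torsion-free, indecomposable pro-$p$ group is either $\mathbb Z_p$ or one-ended.*

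This statement is contained in a preprint of Wingberg [Wi, Corollary 1], and I claim no priority for it. However, I know of no published proof, and the later paper [WZ] regards a pro-$p$ Stallings theorem as unavailable. Section 3 gives a complete proof independent of [Wi].

Theorem D alone does not give Theorems A and C, because the completions are not known in advance to be even virtually torsion-free. Sections 4 and 5 handle torsion, by an argument inspired by Crisp's work on $PD_3$-complexes [Cr]. For earlier uses of Poincaré duality in towers of $p$-covers, see [KZ, We].

## 2. Conventions and quoted results

For pro-$p$ groups and their modules, subgroups are closed, maps and cochains are continuous, and generation is topological. We write $\Phi(G)$ for the Frattini subgroup and $\varepsilon$ for augmentation maps. A derivation satisfies $\delta(gh)=\delta(g)+g\delta(h)$.

The minimal number of generators is additive under $\amalg$. Hence every finitely generated pro-$p$ group is a finite free product of indecomposable groups.

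**(F1)** If a profinite group acts freely on a profinite space, the orbit map has a continuous section [RZ, Lemma 5.6.5]. Hence for $S\le G$, the $S$-module $k[[G]]$ is a product of copies of $k[[S]]$. If $S$ is an infinite pro-$p$ group, then $k[[G]]^S=0$.

**(F2)** (Kurosh theorem [HR, Theorem 4.4].) Let $H$ be a finitely generated subgroup of $G=G_1\amalg\dots\amalg G_n$. Then $H$ is the free product of a free pro-$p$ group and the groups $H\cap gG_ig^{-1}$, for suitable representatives $g$ of $H\backslash G/G_i$. In particular, $H\cap G_i$ is a free factor of $H$. If $H$ is indecomposable and not $\mathbb Z_p$, it is conjugate into some $G_i$.

**(F3)** A finitely generated pro-$p$ group with an open free subgroup is the pro-$p$ completion of the fundamental group of a finite graph of finite $p$-groups, and the vertex groups embed in it [HZ, Theorem 1.1]. Every finite subgroup is conjugate into a vertex group [ZM, Theorem 3.10].

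We may take the graph to be *reduced*: the group of an edge that is not a loop is proper in both adjacent vertex groups. The abstract fundamental group has a free normal subgroup of $p$-power index, so it embeds in its completion.

**(F4)** (Jennings–Lazard; see [DDMS, Chapters 11–12].) Let $w\neq1$ lie in the pro-$p$ group generated by $1+x_1,\dots,1+x_m$ in $k\langle\!\langle x_1,\dots,x_m\rangle\!\rangle$. Then the lowest homogeneous term of $w-1$ is a linear combination of elements $[x_{i_1},\dots,x_{i_a}]^{p^b}$. The brackets are iterated ring commutators.

**(F5)** Let $Y$ be a finite connected complex, or the classifying space of a group of type $FP$. Let $G$ be the pro-$p$ completion of $\Gamma=\pi_1Y$. Derivations from $\Gamma$ to a pro-$p$ $G$-module $B$ extend uniquely to $G$, because $B\rtimes G$ is pro-$p$. Hence $H^1(Y;B)=H^1(G,B)$. Also, naturally in $S\le G$,
$$H_1(Y;\mathbb Z_p[[G/S]])=S^{\rm ab},\qquad H_1(Y;k[[G/S]])=S/\Phi(S).$$
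For open $S$ this is Shapiro's lemma. The general case follows from the exactness of inverse limits of compact modules.

Finally, $H^2(G,k)\to H^2(\Gamma,k)$ is injective. Indeed, if a central extension of $G$ by $k$ splits over $\Gamma$, the splitting extends to $G$.

## 3. Proof of Theorem D

Let $G$ be a finitely generated torsion-free pro-$p$ group. Put $P=G\amalg\langle t\rangle$, where $\langle t\rangle\cong\mathbb Z_p$. Let $\pi:P\to G$ be the retraction killing $t$, and let $N=\ker\pi$. We shall show that every derivation $G\to k[[G]]$ is the linear term of a homomorphic section of $\pi$.

Put $R=k[[P]]$ and $x=t-1$. Then
$$R=\prod_{n\ge0}R_n,\qquad R_n=k[[G^{n+1}]],$$
where $(g_0,\dots,g_n)$ corresponds to the word $g_0xg_1\cdots xg_n$. To see this, note that the product on the right, under concatenation, is an inverse limit of finite local $k$-algebras with residue field $k$. So $t\mapsto1+x$ defines a map to it from $k[[P]]$. Evaluation of words gives the inverse.

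Let $T=\prod_n T_n$ be the closed subalgebra generated by the elements $x_g=gxg^{-1}$. The monomials $x_{g_1}\cdots x_{g_n}$ identify $T_n$ with $k[[G^n]]$. Conjugation by $G$ becomes diagonal left multiplication. In particular, $T_1=k[[G]]$ as a $G$-module.

Put $U_n=1+T_{\ge n}$ for $n\ge1$. Then $U_n/U_{n+1}\cong T_n$ is central in $U_1/U_{n+1}$. The group $N$ is generated by the elements $1+x_g$, so $N\le U_1$. Let $E_n\subset T_n$ be the image of $N\cap U_n$. It is a closed $G$-submodule, and $E_1=T_1$. There is a $G$-equivariant isomorphism
$$NU_n/NU_{n+1}\cong T_n/E_n. \tag{1}$$

**Lemma 3.1.** *The $G$-module $E_n$ is a direct summand of $T_n$.*

*Proof.* The space $E_n$ is topologically spanned by the elements
$$[x_{g_1},\dots,x_{g_a}]^{p^b},\qquad ap^b=n. \tag{2}$$
They lie in $E_n$, being the degree $n$ terms of powers of group commutators. By (F4), they span the image of $E_n$ in $k[Q^n]$ for every finite quotient $Q$ of $G$.

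Each element (2) is supported on a single orbit of the symmetric group $\mathfrak S_n$ on $G^n$.

The group $G$ acts freely on the profinite space $G^n/\mathfrak S_n$. Indeed, an element that preserves a nonempty finite subset of $G$ under left multiplication has finite order. By (F1), there is a closed $\mathfrak S_n$-invariant set $Z\subset G^n$ such that $G\times Z\to G^n$ is a homeomorphism.

Put $E'=E_n\cap k[[Z]]$. Each element (2) lies in $gE'$ for some $g\in G$. Choose a continuous linear retraction $\rho':k[[Z]]\to E'$; one exists by Pontryagin duality. The formula $\rho(gz)=g\rho'(z)$, for $z\in Z$, defines a continuous $G$-map $T_n\to E_n$. It fixes the elements (2), so it is a retraction. ∎

Call a continuous algebra endomorphism $\alpha$ of $R$ *special* if $\alpha(x)=x$ and
$$u_\alpha(g):=\alpha(g)g^{-1}\in U_1\quad\text{for all }g\in G.$$
Then $\alpha(x_g)=u_\alpha(g)x_gu_\alpha(g)^{-1}$, so $\alpha$ preserves $T$ and its filtration. Special endomorphisms are closed under composition, and
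$$u_\alpha(gh)=u_\alpha(g)\cdot g\,u_\alpha(h)\,g^{-1},\qquad u_{\beta\alpha}(g)=\beta(u_\alpha(g))\,u_\beta(g). \tag{3}$$

**Lemma 3.2.** *For $n\ge1$ and any derivation $e:G\to T_n$, there is a special $\beta$ with $u_\beta(g)\equiv1+e(g)\pmod{T_{>n}}$.*

*Proof.* Define a continuous linear map $D:R\to R$, raising degree by $n$, by
$$D(g_0xg_1\cdots xg_m)=e(g_0)\,g_0xg_1\cdots xg_m.$$
If $v_0$ denotes the degree zero part of $v$, then
$$D(vw)=D(v)w+v_0D(w).$$
It suffices to check this on words. If $v$ has positive degree, then $v$ and $vw$ have the same first letter. If $v\in G$, the formula is the derivation identity for $e$.

The operator $1-D$ is invertible. Put
$$\phi(g)=(1-D)^{-1}g=\sum_{j\ge0}D^jg.$$
Since $D$ multiplies each word on the left by an element of $T_n$, we have $\phi(g)\in(1+e(g)+T_{>n})g$. Moreover,
$$(1-D)\big(\phi(g)\phi(h)\big)=\big((1-D)\phi(g)\big)\phi(h)-gD\phi(h)=g(1-D)\phi(h)=gh.$$
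Thus $\phi$ is a homomorphism from $G$ to the pro-$p$ group of units of augmentation 1. Together with $t\mapsto t$, it defines the required endomorphism of $R=k[[P]]$. ∎

**Proposition 3.3.** *For every derivation $\delta:G\to T_1$ there is a homomorphism $\sigma:G\to P$ with $\pi\sigma=\mathrm{id}$ and $\sigma(g)g^{-1}\equiv1+\delta(g)\pmod{T_{\ge2}}$.*

*Proof.* We construct special endomorphisms $\alpha_n$, for $n\ge2$, such that $u_n:=u_{\alpha_n}$ takes values in $NU_n$ and $u_{n+1}\equiv u_n\pmod{U_n}$. Obtain $\alpha_2$ by applying Lemma 3.2 to $\delta$; note that $NU_2=U_1$.

Suppose $\alpha_n$ is given. By (1) and (3), $u_n$ induces a derivation $G\to T_n/E_n$. By Lemma 3.1 it lifts to a derivation $e:G\to T_n$. Apply Lemma 3.2 to $-e$ to obtain $\beta$, and put $\alpha_{n+1}=\beta\alpha_n$.

Since $u_\beta$ takes values in $U_n$, we have $\beta(x_g)\equiv x_g\pmod{T_{>n}}$. So $\beta$ induces the identity on $T/T_{>n}$, and (3) gives
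$$u_{n+1}(g)\equiv u_n(g)(1-e(g))\pmod{U_{n+1}}.$$
The right side lies in $NU_{n+1}$ by the choice of $e$. This completes the induction.

The maps $u_n$ converge uniformly to a continuous map $u:G\to\bigcap_nNU_n=N$ satisfying the first identity in (3). Put $\sigma(g)=u(g)g$. ∎

*Proof of Theorem D.* Suppose that $G$ is indecomposable and not $\mathbb Z_p$. Take a derivation $\delta:G\to k[[G]]$, and let $\sigma$ be as above.

By (F2), the subgroup $\sigma(G)\cong G$ is conjugate into $G$ or into $\langle t\rangle$. The second case is impossible, since $G$ is not procyclic. As $P=NG$, we get $\sigma(G)\le yGy^{-1}$ for some $y\in N$. Applying $\pi$ shows that $\sigma(g)=ygy^{-1}$.

If $y_1\in T_1$ is the linear term of $y$, then $\delta(g)=(1-g)y_1$. So every derivation is inner. Finally, $G$ is infinite because it is nontrivial and torsion-free. ∎

## 4. Approximation by virtually free groups

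In this section $G$ is any finitely generated pro-$p$ group, possibly with torsion.

**Lemma 4.1.** *Let $\delta:G\to\mathbb Z_p[[G]]$ be a derivation and let $U$ be an open normal subgroup. There is a normal subgroup $K$ of $G$, contained in $U$, such that $U/K$ is free pro-$p$ and $\delta$ descends to a derivation $G/K\to\mathbb Z_p[[G/K]]$.*

*Proof.* For $K$ normal in $G$, let $\delta_K:G\to\mathbb Z_p[[G/K]]$ be the induced derivation. Call $K$ *null* if $\delta_K(K)=0$. This is exactly the condition for $\delta$ to descend.

The zero set of a derivation is a closed subgroup. So the null subgroups contained in $U$ generate a null subgroup $K$. Dividing by $K$, we may assume that $U$ contains no nontrivial null subgroup. We must show that $U$ is free.

Let $S\le U$ be finitely generated with $H^1(S,k[[S]])=0$. We claim that $S=1$. By (F1), $H^1(S,k[[G]])=0$. So multiplication by $p$ is surjective on the abelian pro-$p$ group $H^1(S,\mathbb Z_p[[G]])$, and this group is therefore zero. Thus there is an $a$ with $\delta(g)=(g-1)a$ for all $g\in S$.

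Let $K'\le U$ be the normal closure of $S$ in $G$. Then $\delta_{K'}$ vanishes on $S$. Since $K'$ acts trivially on the coefficients, also
$$\delta_{K'}(hgh^{-1})=h\,\delta_{K'}(g)=0\qquad(g\in S,\ h\in G).$$
So $K'$ is null, which proves the claim.

Taking $S$ finite shows that $U$ is torsion-free. The claim also shows that no free factor of $U$ is one-ended. By Theorem D, all indecomposable free factors of $U$ are $\mathbb Z_p$. ∎

**Lemma 4.2.** *Suppose that every open normal subgroup of $G$ contains a normal subgroup $K$ of $G$ such that $G/K$ is a nontrivial free product. Then $G$ is a nontrivial free product.*

*Proof.* Let $n$ be the minimal number of generators of $G$. Let $\Omega$ be the compact space of tuples $(m;g_1,\dots,g_n)$ such that $0<m<n$ and the $g_j$ generate $G$. Let $\iota_1,\iota_2:G\to G\amalg G$ be the two inclusions.

For $V$ open and normal in $G\amalg G$, let $\Omega_V$ be the set of tuples for which
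$$g_j\mapsto\iota_1(g_j)\quad(j\le m),\qquad g_j\mapsto\iota_2(g_j)\quad(j>m)$$
defines a homomorphism $G\to(G\amalg G)/V$. This set is closed, since there are only finitely many homomorphisms from $G$ to a finite group.

It is also nonempty. Choose $K\le\Phi(G)\cap\iota_1^{-1}V\cap\iota_2^{-1}V$ as in the hypothesis, and lift minimal generating sets of the two factors of $G/K$.

By compactness, some tuple lies in every $\Omega_V$. It defines a homomorphism $\sigma:G\to G\amalg G$, which is injective because the folding map is a left inverse. By (F2), $\sigma(G)\cap\iota_1(G)$ is a free factor of $\sigma(G)$. It contains $\sigma(g_1)\ne1$ and does not contain $\sigma(g_n)$. ∎

## 5. Proof of Theorem C

Let $M$ be the manifold, or the classifying space of the $PD_3$-group, and let $G$ be the pro-$p$ completion of $\Gamma=\pi_1M$. In both cases, cap product gives isomorphisms $H^i(M;B)\cong H_{3-i}(M;B)$, natural in $B$. These groups are computed from a complex of finitely generated projective $\mathbb Z\Gamma$-modules in degrees $0,\dots,3$.

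### Factors with torsion

**Proposition 5.1.** *Let $C\le G$ have order $p$, and let $U$ be an open normal subgroup with $U\cap C=1$. There is a normal subgroup $K$ of $G$, contained in $U$, such that $G/K$ has a finite free factor $Q$ whose unique subgroup of order $p$ is the image of $C$.*

*Proof.* **Step 1: a cohomology class on a virtually free quotient.** Write $C=\langle c\rangle$ and $\Lambda=\mathbb Z_p[[G]]$. Right multiplication by $1+c+\dots+c^{p-1}$ and by $c-1$ gives an exact sequence of left modules
$$0\to\mathbb Z_p[[G/C]]\to\Lambda\to\Lambda(c-1)\to0. \tag{4}$$
By duality and (F5),
$$H^2(M;\mathbb Z_p[[G/C]])\cong C,\qquad H^2(M;\Lambda)=0.$$
Let $\xi$ be the class corresponding to $c$. It is the image, under the connecting map of (4), of the class of a derivation $\delta:G\to\Lambda(c-1)\subset\Lambda$.

Apply Lemma 4.1 to $\delta$ and $U$. Put $\bar G=G/K$, and identify $C$ with its image. The group $\bar G$ is virtually free. The descended derivation and the sequence (4) for $\bar G$ give a class
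$$\bar\xi\in H^2(\bar G,\mathbb Z_p[[\bar G/C]]).$$
By naturality, its pullback to $M$ is the image of $\xi$. It has the following property.

> $(*)$ If $W\le\bar G$ is open and $c\in W\setminus\Phi(W)$, then $\bar\xi$ has nonzero image in $H^2(\bar G,\mathbb Z_p[\bar G/W])$.

Indeed, let $\tilde W\le G$ be the preimage of $W$. Under the isomorphism $H^2(M;\mathbb Z_p[G/\tilde W])\cong\tilde W^{\rm ab}$, the pullback of this image is the class of $c$. That class is nonzero.

**Step 2: every abelian subgroup $A$ of $\bar G$ containing $C$ is finite cyclic.** Suppose not. Then $A$ is not procyclic, since it has torsion. Choose an open normal free subgroup $F$ of $\bar G$ such that $AF/F$ is not cyclic. As $C\cap F=1$, there is $z\in A$ such that the images of $c$ and $z$ generate a subgroup $(\mathbb Z/p)^2$ of $\bar G/F$. Put
$$W=F\langle c,z\rangle,\qquad W_1=FC.$$
Then $c\notin\Phi(W)$.

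Restrict $\bar\xi$ to $W$, and project the coefficients onto the summand $\mathbb Z_p[[W/C]]$. Call the result $\eta\in H^2(W,\mathbb Z_p[[W/C]])$. By $(*)$ and Shapiro's lemma,
$$0\ne\varepsilon_*\eta\in H^2(W,\mathbb Z_p).$$

We show that $\varepsilon_*\eta$ restricts to zero on every subgroup $E\le W$ of order $p$. If $E$ is not conjugate to $C$ in $W$, it acts freely on $W/C$. Then $H^2(E,\mathbb Z_p[[W/C]])=0$ by (F1).

It remains to treat $E=C$. The augmentation factors through $\mathbb Z_p[W/W_1]$, on which $C$ acts trivially. Consider the image of $\eta$ in
$$H^2(C,\mathbb Z_p[W/W_1])\cong k[W/W_1].$$
It is invariant under multiplication by $z$, because it is restricted from $W$ and $z$ centralizes $C$. Since $z$ generates the group $W/W_1$ of order $p$, every invariant element has augmentation zero. So the restriction vanishes in this case too.

The class $\varepsilon_*\eta$ restricts to zero on the free group $F$, so it is killed by $[W:F]=p^2$. It is therefore the Bockstein of a homomorphism $\chi:W\to\mathbb Z/p^2$. For finite $E$, the Bockstein $\operatorname{Hom}(E,\mathbb Z/p^2)\to H^2(E,\mathbb Z_p)$ is injective. Hence $\chi$ kills all elements of order $p$.

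Finite subgroups of $W$ embed in $W/F\cong(\mathbb Z/p)^2$, so $\chi$ kills all of them. Apply (F3) to $W$. Then $\chi$ factors through the free pro-$p$ group obtained by killing the vertex groups. So $\chi$ lifts to $\mathbb Z_p$, and its Bockstein is zero. This is a contradiction.

**Step 3: the finite free factor.** In any finite subgroup of $\bar G$ containing $C$, the subgroup $C$ is central and is the only subgroup of order $p$. Indeed, Step 2 first shows that a central subgroup of order $p$ equals $C$. It then shows the same for every subgroup of order $p$.

Choose a reduced graph of groups for $\bar G$ as in (F3). After conjugating, $C$ lies in a vertex group $Q$. Suppose that an edge at this vertex has a nontrivial group $E$.

- If the edge is a loop, both images of $E$ in $Q$ have $C$ as their only subgroup of order $p$. So the stable letter normalizes $C$. It then centralizes $C$, since $\bar G$ is pro-$p$.
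- Otherwise $C$ is central in the amalgam $Q*_EQ'$ of the two adjacent vertex groups. This amalgam contains an element of infinite order, since the graph is reduced.

The abstract fundamental group embeds in $\bar G$. So in both cases an element of infinite order centralizes $C$, contrary to Step 2. Hence all edges at this vertex have trivial groups, and $Q$ is a free factor. ∎

**Corollary 5.2.** *An indecomposable free factor $H$ of $G$ that has torsion is finite cyclic or generalized quaternion.*

*Proof.* Choose $C\le H$ of order $p$, and an open normal subgroup $U_0$ of $G$ with $U_0\cap C=1$. For each open normal $U\le U_0$, take $K$ and $Q$ as in Proposition 5.1, and put $\bar H=HK/K$.

By (F2), $\bar H\cap Q$ is a nontrivial free factor of $\bar H$. If it were proper for arbitrarily small $U$, Lemma 4.2 would decompose $H$. So $\bar H\le Q$ for all sufficiently small $U$.

Every nontrivial subgroup of $Q$ contains the image of $C$, so $Q\cap(U_0/K)=1$. Hence $H\cap U_0\le K\le U$ for all sufficiently small $U$, and $H\cap U_0=1$. Thus $H$ is a finite $p$-group that embeds in some $Q$. It has a unique subgroup of order $p$, so it is cyclic or generalized quaternion. ∎

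### Torsion-free factors

By Theorem D, the other indecomposable factors are $\mathbb Z_p$ or one-ended. The next proposition therefore completes the proof of Theorem C.

**Proposition 5.3.** *If $G=H\amalg H'$ and $H$ is one-ended, then $H$ is a pro-$p$ $PD_3$-group.*

*Proof.* Let $B=k[[H]]$, with $G$ acting through the retraction $G\to H$. This ring is local. Put $m=\dim H^1(H',k)$. We exchange left and right $B$-modules using $h\mapsto h^{-1}$.

We have $H_0(M;B)=k$ and $H_3(M;B)\cong B^H=0$. Next, all derivations $H\to B$ are inner and $H'$ acts trivially, so
$$H^1(M;B)=\operatorname{Hom}(H',B).$$
This module is free of rank $m$. Under $\varepsilon$, a basis maps to a basis of $H^1(H',k)\subset H^1(M;k)$.

By (F5), $H_1(M;B)=N/\Phi(N)$, where $N=\ker(G\to H)$. The universal property of $H\amalg H'$ gives
$$\operatorname{Hom}_B(N/\Phi(N),V)=\operatorname{Hom}(H',V)$$
for every profinite $B$-module $V$. So $H_1(M;B)$ is also free of rank $m$, and a basis maps to a basis of $H_1(H',k)\subset H_1(M;k)$.

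By duality, $H_2(M;B)$ and $H^2(M;B)$ are free of rank $m$ as well. Consider the evaluation maps
$$H^i(M;B)\to\operatorname{Hom}_B(H_i(M;B),B),\qquad i=1,2. \tag{5}$$
For $i=1$, applying $\varepsilon$ to the matrix of (5) gives the perfect pairing of $H^1(H',k)$ with $H_1(H',k)$. For $i=2$, it gives the pairing of their Poincaré duals, which is the same up to sign and transposition. Since $B$ is local, both maps (5) are isomorphisms.

Let $\mathcal C$ be the finite complex of free $B$-modules computing $H_*(M;B)$. Let $\mathcal E$ consist of $H_1(M;B)$ and $H_2(M;B)$ in degrees 1 and 2, with zero differential. Choosing representing cycles gives a chain map $\mathcal E\to\mathcal C$.

Its cone is a finitely generated free resolution of $k$ of length 3. Dualizing the cone and using (5) gives
$$H^i(H,B)=0\quad(i\ne3),\qquad H^3(H,B)\cong H^3(M;B)\cong k.$$
These properties characterize pro-$p$ $PD_3$-groups [NSW, Chapter III, §§4 and 7]. ∎

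## 6. Proof of Theorem A

Let $X$ be the exterior of $L$, and put $G=G_L$ and $A=k[[G]]$. Let $(\mu_j,\lambda_j)$ be the image in $G$ of a commuting meridian and preferred longitude of the $j$th component. The $\mu_j$ form a basis of $G^{\rm ab}\cong\mathbb Z_p^d$, and the $\mu_j$-coordinate of $\lambda_j$ is zero.

**Lemma 6.1.** *The group $G$ is torsion-free, and each of its indecomposable free factors is $\mathbb Z_p$ or one-ended.*

*Proof.* The double $M$ of $X$ is closed and orientable, and it retracts onto $X$. So $G$ embeds in the pro-$p$ completion of $\pi_1M$.

By Theorem C and (F2), each indecomposable free factor of $G$ is finite or torsion-free. A finite factor would give torsion in $G^{\rm ab}$. So all factors are torsion-free, and so is $G$, by (F2) applied to finite subgroups. Now apply Theorem D. ∎

**Proposition 6.2.** *There is a partition $\{1,\dots,d\}=I_1\sqcup\dots\sqcup I_s$ with the following property. After each pair $(\mu_j,\lambda_j)$ is replaced by a conjugate pair,*
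$$G=G_1\amalg\dots\amalg G_s,\qquad G_i=\langle\mu_j:j\in I_i\rangle,$$
*where $G_i$ is indecomposable and contains $\lambda_j$ for all $j\in I_i$.*

*Proof.* Write $G=H_1\amalg\dots\amalg H_m\amalg F$, with the $H_i$ indecomposable and one-ended, and $F$ free. Put $J_0=\{j:\lambda_j=1\}$.

For $j\notin J_0$, torsion-freeness and the $\mu_j$-coordinate show that $\langle\mu_j,\lambda_j\rangle\cong\mathbb Z_p^2$. By (F2), we may conjugate this pair into some $H_i$. Let $J_i$ be the set of indices assigned to $H_i$ in this way.

Now let $j\in J_0$. The local system $A$ is trivial along the $j$th longitude. So this curve carries a class in $H_1(\partial X;A)$ whose augmentation is its usual class in $H_1(\partial X;k)$. By (F5), $H_1(X;A)=0$. The class therefore lifts to
$$H_2(X,\partial X;A)\cong H^1(X;A)=H^1(G,A).$$

Let $\delta_j$ be a derivation representing a lift, and put $\chi_j=\varepsilon\delta_j:G\to k$. The restriction of $\chi_j$ to $\partial X$ is, up to sign, Poincaré dual to the $j$th longitude. Hence
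$$\chi_j(\mu_j)=\pm1,\qquad\chi_j(\mu_l)=0\quad(l\ne j).$$
On each one-ended group $H_i$, the derivation $\delta_j$ is inner, by (F1). So $\chi_j(H_i)=0$.

Put $V_i=H_i/\Phi(H_i)\subset G/\Phi(G)$. We have shown that
$$\operatorname{span}(\mu_j:j\in J_i)\subset V_i,\qquad V_1\oplus\dots\oplus V_m\subset\operatorname{span}(\mu_j:j\notin J_0).$$
Counting dimensions, all these inclusions are equalities. So $H_i=\langle\mu_j:j\in J_i\rangle$, and $F$ has rank $|J_0|$.

Consider the endomorphism of $G$ that fixes each $H_i$ and sends a basis of $F$ to the $\mu_j$ with $j\in J_0$. It is surjective. It is therefore an automorphism, since finitely generated profinite groups are Hopfian. Thus
$$G=H_1\amalg\dots\amalg H_m\amalg\coprod_{j\in J_0}\langle\mu_j\rangle.$$
Take as parts the sets $J_1,\dots,J_m$ and the singletons in $J_0$. ∎

*Proof of Theorem A(1).* For $J\subset\{1,\dots,d\}$, let $L(J)$ be the corresponding sublink. Its completed group is obtained from $G$ by killing the other meridians. So Proposition 6.2 gives $G_{L(I_i)}\cong G_i$, and more generally
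$$G_{L(J)}\cong\coprod_iG_{L(J\cap I_i)}.$$
A factor is nontrivial exactly when $J\cap I_i\ne\emptyset$. Thus each $L(I_i)$ is $p$-connected, and every $p$-connected sublink lies in one of them. These are the sublinks $L_i$.

*Proof of (2).* Suppose first that $L$ is $p$-connected. Then $L$ is nonsplit, so $X$ is aspherical by the sphere theorem. If $d=1$, then $G=\mathbb Z_p$ and $X$ is a homology circle, so the assertion holds.

If $d\ge2$, then $G$ is one-ended by Lemma 6.1, so $H^1(X;A)=0$. Also $H^0(\partial X;A)=0$ by (F1), because meridians have infinite order in $G$. Hence
$$H_2(X;A)\cong H^1(X,\partial X;A)=0.$$
Moreover $H_1(X;A)=0$ and $H_0(X;A)=k$.

Replace $X$ by a homotopy equivalent finite 2-complex. Its chain complex with coefficients in $A$ is then a free resolution of $k$ of length 2. So $\operatorname{cd}G\le2$, and applying $\operatorname{Hom}_A(-,k)$ gives $H^*(G,k)\cong H^*(X;k)$.

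For general $L$, use (1) and the fact that cohomology in positive degrees turns free products into direct sums. By Alexander duality, $\dim H^2(S^3\setminus L_i;k)=|I_i|-1$. These numbers sum to $d-s$.

*Proof of (3).* The group $\Gamma_L$ is the free product of the groups of its $r$ nonsplit pieces, whose exteriors are aspherical. So $\dim H^2(\Gamma_L,k)=d-r$, and the higher cohomology vanishes. Now use (2) and (F5). ∎

## 7. Proof of Corollary B

**Lemma 7.1.** *A detected link is $p$-connected for every $p$.*

*Proof.* Suppose that $s\ge2$ in Proposition 6.2. We show that $L$ is not detected.

*The Alexander polynomial.* Choose $t_1,\dots,t_d\in1+p\mathbb Z_p$ algebraically independent over $\mathbb Q$. Define a character $\psi$ of $G$ by $\psi(\mu_j)=t_j$. There is a derivation $\delta:G\to\mathbb Z_p(\psi)$ that is zero on $G_1$ and equals $\psi-1$ on the other factors.

Suppose that $\delta=(\psi-1)a$ on $\Gamma_L$ for some $a\in\mathbb Q_p$. By density the same holds on $G$. Restricting to $G_1$ gives $a=0$, and restricting to $G_2$ gives $a=1$. Hence $H^1(\Gamma_L,\mathbb Q_p(\psi))\ne0$.

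The $t_j$ embed the field $\mathbb Q(t_1,\dots,t_d)$ of rational functions in $\mathbb Q_p$. So the first homology of the maximal abelian cover of $X$ is not a torsion module over the Laurent polynomial ring. That is, the Alexander polynomial is zero.

*Milnor invariants.* Suppose that all invariants of length less than $n$ vanish. By [Mi], $\Gamma_L/\gamma_n\Gamma_L$ is free nilpotent on the meridians, and the longitudes lie in $\gamma_{n-1}\Gamma_L$. Thus $\gamma_{n-1}G/\gamma_nG$ is the degree $n-1$ part of the free $\mathbb Z_p$-Lie algebra on $G^{\rm ab}$. Viewed in $(G^{\rm ab})^{\otimes(n-1)}$, the class of $\lambda_j$ is
$$\sum\bar\mu(j_1\dots j_{n-1}j)\ \mu_{j_1}\otimes\dots\otimes\mu_{j_{n-1}}.$$

If $j\in I_i$, the retraction onto $G_i$ fixes $\lambda_j$ and the meridians indexed by $I_i$, and kills the other meridians. So every nonzero invariant of length $n$ has all its indices in a single $I_i$. It cannot involve all the components. ∎

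*Proof of (1).* By Lemma 7.1, each detected sublink lies in a single $L_i$. If the graph is connected, then $s=1$ for every $p$, and Theorem A applies. A two-component link with nonzero linking number is detected, since the linking number is the Milnor invariant of length 2.

*Proof of (2).* An alternating link is a split union of links with connected alternating diagrams. These have nonzero Alexander polynomial [Cw], so they are $p$-connected. Hence $s=r$ for every $p$.

*Proof of (3).* If some Milnor invariant is nonzero, then a shortest one involves all the components, so $L$ is detected. If all of them vanish, then $\Gamma_L$ has the nilpotent quotients of a free group of rank $d$ [Mi]. Then $G_L$ is free, so $s=d>1=r$. This last obstruction is the one used in [BR].

*Proof of (4).* Let $L'$ be the $(2,2\ell)$ torus link. Its linking number is $\ell$, and
$$\Gamma_{L'}=\langle a,b\mid[a^\ell,b]=1\rangle.$$
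Put $u=[a,b]$ and $v=[a,b^2]$. Represent $u$ and $v$ by an embedded wedge of two circles in $S^3\setminus L'$, and thicken it to a once-punctured torus $\Sigma$. Let $K=\partial\Sigma$ and $L=L'\cup K$. The longitude of $K$ maps to a conjugate of $[u,v]^{\pm1}$ in $\Gamma_{L'}$.

Suppose that $p\mid\ell$. Then $\Gamma_{L'}$ maps onto the residually $p$ group $\mathbb Z/p*\mathbb Z$. There $u$ and $v$ are distinct members of a free basis of the commutator subgroup, so $[u,v]\ne1$. Hence the longitude of $K$ is nontrivial in $G_L$.

By Proposition 6.2, a component that forms a part by itself has trivial longitude. So $K$ does not form a part by itself. Since $L'$ is $p$-connected by Lemma 7.1, we get $s=1$. Thus $\Gamma_L$ is $p$-good. As $\ell\ge2$, such a prime exists, so $L$ is nonsplit.

Suppose now that $p\nmid\ell$. Cut the exterior of $L$ along $\Sigma$. The fundamental group of the result maps to $H_1(S^3\setminus L')=\mathbb Z^2$, and this map kills both copies of $\pi_1\Sigma$. By van Kampen's theorem it extends to a homomorphism
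$$f:\Gamma_L\to\mathbb Z^2*\mathbb Z$$
sending the stable letter to a generator of the second factor.

The map $f$ is an isomorphism on $H_1$. The boundary torus of a component of $L'$ maps to $\pm\ell$ times a generator of $H_2(\mathbb Z^2*\mathbb Z)$, so $f$ is surjective on $H_2(-;k)$.

By Stallings' theorem [St], a homomorphism of finitely generated groups that is bijective on $H_1(-;k)$ and surjective on $H_2(-;k)$ induces an isomorphism of pro-$p$ completions. So $G_L\cong\mathbb Z_p^2\amalg\mathbb Z_p$. Since $L$ is nonsplit, $\Gamma_L$ is not $p$-good. ∎
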